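\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\begin{center}{\Large\bf Heat equation and Fourier's law for the planar Ising model with conserved energy}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\begin{center}{\bf Abstract}\end{center}
\noindent In an Ising dynamics with conserved energy, a spin flips only by trading energy with kinetic degrees of freedom next to it. We consider a stochastic, non-gradient dynamics of this kind on a two-dimensional cylinder whose ends touch two heat baths. For arbitrary positive temperatures, on either side of the Curie point, we prove that the energy profile follows a nonlinear heat equation in the diffusive limit, and that the stationary state obeys Fourier's law with the Green--Kubo conductivity. In the ordered phase, the strong mixing and spectral gap hypotheses of the non-gradient method fail on a whole interval of temperatures. We prove Varadhan's decomposition of closed forms in this phase, with superpolynomial relaxation of the Glauber dynamics in place of a gap.}

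\section{Introduction}

An Ising dynamics with conserved energy models a thermally insulated magnet. In the version studied here, each site $x$ of the square lattice carries a spin $\sigma_x=\pm1$ and $k_x\in\{0,1\}$ quanta of kinetic energy. The energy of $\eta=(\sigma,k)$ is
\[
H=\sum_x h_x,\qquad h_x:=k_x+\frac14\sum_{y\sim x}\mathbf 1\{\sigma_x\ne\sigma_y\},
\]
and the generator is
\begin{equation}\label{gen}
(Lf)(\eta)=\sum_b c_b(\eta)\big(f(\eta^b)-f(\eta)\big).
\end{equation}
The sum runs over local moves that preserve $H$. Either a quantum hops to a neighbouring site, or a spin flips while quanta next to it are absorbed or emitted. No temperature enters \eqref{gen}; the local temperature is read off from the density of quanta.

This coupling of spins to kinetic energy goes back to Creutz \cite{C}, whose dynamics is deterministic and has immobile quanta. Such models are used to study heat conduction through a phase transition, and simulations support Fourier's law at all temperatures \cite{HG,STM}. The general problem of deriving Fourier's law is surveyed in \cite{BLR}.

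For stochastic dynamics, the known proofs fall into two classes. If the microscopic current is a discrete gradient, the entropy method \cite{GPV,ELS} applies, and it allows phase transitions \cite{R}. Otherwise one uses the non-gradient method of Varadhan \cite{V} and Quastel \cite{Q}; see also \cite{FUY}, and \cite{KLO} for stationary states. Its main step is a decomposition of closed forms, deduced from a diffusive spectral gap estimate (see \cite{BS} for a general version with product measures). Varadhan and Yau \cite{VY} extended the method to Gibbs measures under a strong mixing condition, and theirs is the result closest to ours. We know of no non-gradient result that covers a phase with broken symmetry.

When energy is the conserved quantity, such a phase cannot be treated as an exceptional point. Every temperature below the critical one has two pure phases, and the Glauber gap in a large box tends to zero even with plus boundary conditions \cite{BM}.

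Our purpose is to derive the macroscopic laws of heat conduction for \eqref{gen} at all positive temperatures. We put the system on an $N\times N$ cylinder between baths at temperatures $T_-$ and $T_+$. We show that, on the time scale $N^2$, the energy density $e$ and the temperature $T$ solve
\[
\partial_t e=\operatorname{div}\big(\kappa(T)\nabla T\big),
\]
where $\kappa$ is the Green--Kubo conductivity. In the stationary state, the heat flux per unit width is
\[
\frac1N\int_{T_+}^{T_-}\kappa(T)\,dT+o\Big(\frac1N\Big).
\]

The main new ingredient is the decomposition of closed forms in the ordered phase. As in \cite{V}, we average a potential over a box of side $n$, and must show that each boundary term is $o(n)$. We split this term in two. Carrying energy over a distance $n$ costs $o(n)$, by the sublinearity of mean-zero cocycles familiar from homogenization (see e.g.\ \cite{BiS}). Rearranging nearby spins is slow, but it may be allowed a time equal to a small power of $n$. For this reason superpolynomial relaxation \cite{LMST} can replace a gap. A martingale decomposition in the manner of \cite{LY} then controls the potential. The critical temperature, and the frozen configurations without quanta, are handled by comparing entropy production with the macroscopic entropy balance, in the spirit of \cite{SS,FS}, and by a commutator estimate of the type used in \cite{DL}.

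Section~\ref{s2} collects the facts on the Ising model that we use. The dynamics is defined in Section~\ref{s3}, and the conductivity in Section~\ref{s4}. The results are stated in Section~\ref{s5} and proved in Section~\ref{s6}.

\section{Gibbs measures and Glauber dynamics}\label{s2}

Let $\Omega:=(\{-1,1\}\times\{0,1\})^{\Z^2}$ and $(\tau_x\omega)_y:=\omega_{x+y}$. We write $v_1,v_2$ for the unit vectors and $B(y,r):=\{x\in\Z^2:|x-y|_\infty\le r\}$. The $\sigma_x$ and $k_x$ are called \emph{variables}. A function is \emph{local} if it depends on finitely many variables. A function or measure is \emph{even} if it is invariant under $\sigma\mapsto-\sigma$.

A Gibbs measure for $\beta H$, $\beta\in\R$, is the product of an Ising Gibbs measure with coupling $\beta/4$ and the Bernoulli measure with density
\[
\rho(\beta):=(1+\exp\beta)^{-1}.
\]
The critical value is $\beta_c=2\log(1+\sqrt2)$. Negative $\beta$ reduces to positive $\beta$ by reversing the spins of one sublattice.

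\begin{theorem}[\cite{O,A,Hi}]\label{static}
The pressure $p(\beta)$ is convex and $C^1$ on $\R$, and analytic on $\R\setminus\{\pm\beta_c\}$. For each $\beta\in\R$ there is exactly one even Gibbs measure $\mu_\beta$. For $\beta\ge0$ it is the average of the plus and minus phases $\mu^\pm_\beta$.
\end{theorem}

The energy density $\eps(\beta):=\mu_\beta(h_0)=-p'(\beta)$ is a decreasing homeomorphism of $\R$ onto $(0,2)$, and $\eps'\le-\rho(1-\rho)$ away from $\pm\beta_c$. The entropy
\[
s(e):=\inf_{\beta\in\R}\big(p(\beta)+\beta e\big),\qquad e\in[0,2],
\]
is continuous and concave, with $s'(\eps(\beta))=\beta$.

\begin{theorem}\label{mix}
Let $\beta>0$, $\beta\ne\beta_c$, and $m^*:=\mu_\beta^+(\sigma_0)$. Let $\mu^+_{\beta,r}$ be the Gibbs measure in $B(0,r)$ with plus boundary conditions. There are $C,c>0$ such that{\rm:}

{\rm(i)} $\mu^+_{\beta,r}(\sigma_0)-m^*\le C\exp(-cr)$, and $\Cov(\sigma_x,\sigma_y)\le C\exp(-c|x-y|)$ under $\mu_\beta^+$.

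{\rm(ii)} The heat-bath Glauber dynamics for the spins under $\mu^+_{\beta,r}$, $r=2^j-1$, has mixing time at most $Cr^{C\log r}$.
\end{theorem}

Part (i) is classical; see \cite{ABF,CCS} and the account in \cite{DGR}. Part (ii) follows from \cite{MO,MOS} if $\beta<\beta_c$, and is \cite[Corollary~2]{LMST} if $\beta>\beta_c$. A polynomial bound is now known \cite{GG}, but we do not need it.

Let $m_t$ be the mean spin at time $t$ of the Glauber dynamics on $\Z^2$ started from all plus. By monotonicity we may compare with a box of radius of order $\log^2t$. This gives
\begin{equation}\label{relax}
0\le m_t-m^*=O(t^{-a})\quad\text{for every }a>0.
\end{equation}

We also need two consequences of the FKG inequality for $\mu_\beta^+$. If $D\subset\Z^2$ is finite or cofinite, the conditional means of the spins given $\sigma_D$ are increasing. Hence
\begin{equation}\label{condcov}
0\le\Cov(\sigma_x,\sigma_y\mid\sigma_D),\qquad
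\E\Cov(\sigma_x,\sigma_y\mid\sigma_D)\le C\exp(-c|x-y|).
\end{equation}
If $f$ depends on the spins in a finite set $S$, then $\|f\|_\infty\sum_{x\in S}\sigma_x\pm f$ are increasing. So, for $g$ depending on the spins in $S'$,
\begin{equation}\label{cov}
|\Cov(f,g)|\le C\|f\|_\infty\|g\|_\infty\sum_{x\in S,\,y\in S'}\exp(-c|x-y|).
\end{equation}

\section{Dynamics with conserved energy}\label{s3}

There are two kinds of moves.

An \emph{exchange} $b=\{x,y\}$, $x\sim y$, interchanges $k_x$ and $k_y$. Its support is $\{x,y\}$.

A \emph{flip} $b=(x,S)$, where $S$ consists of one or two neighbours of $x$, replaces $\sigma_x$ by $-\sigma_x$ and $k_y$ by $1-k_y$ for $y\in S$, provided this preserves $H$. Otherwise it does nothing. Its support consists of $x$ and its four neighbours. Reversing a spin changes $H$ by an integer in $[-2,2]$, so any spin can be flipped if the quanta around it are suitably placed.

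Each move $\eta\mapsto\eta^b$ is an involution and preserves every Gibbs measure. We write $\nabla_bf(\eta):=f(\eta^b)-f(\eta)$. The rate $c_b$ is any strictly positive function of the variables in the support of $b$ with $c_b(\eta^b)=c_b(\eta)$. We assume that the rates are even and covariant under all symmetries of $\Z^2$. The basic example is $c_b\equiv1$.

\begin{remark}{\rm
The dynamics with $c_b\equiv1$ is non-gradient. Take a single minus spin at $0$ and a single quantum at $v_1$. The only possible flips emit two quanta into the three vacant neighbours of $0$, so the total energy current is $-2v_1$. A gradient current would sum to zero.
}\end{remark}

Let $\Lambda_N:=\{1,\dots,N\}\times(\Z/N\Z)$, with $H$ defined through the edges of this cylinder. In \eqref{gen} we keep the moves supported in $\Lambda_N$. Fix $\beta_\pm=1/T_\pm\in(0,\infty)$. The left bath reverses each variable at a site with $x_1=1$ at rate $(1+\exp(\beta_-\Delta H))^{-1}$, where $\Delta H$ is the resulting change of energy. The right bath acts in the same way at $x_1=N$, with $\beta_+$.

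The resulting chain $\eta(t)$ is irreducible, because the baths and the exchanges can produce any arrangement of quanta. Let $\nu^N$ be its stationary law. Let $Q_N$ be the mean energy supplied per unit time by the left bath under $\nu^N$.

Put $U:=(0,1)\times(\R/\Z)$ and divide it into $N^2$ squares indexed by $\Lambda_N$. The profiles $e^N(\eta)$ and $\rho^N(\eta)$ are the functions on $U$ equal to $h_x$ and $k_x$ on the square $x$. Profiles are given the weak topology of $L^2(U)$. Finally, $S(\nu):=-\sum_\eta\nu(\eta)\log\nu(\eta)$.

\section{Closed forms and conductivity}\label{s4}

A \emph{form} is a family $\xi=(\xi_b)$ of functions on $\Omega$, indexed by the moves, with $\xi_{b+x}=\xi_b\circ\tau_x$. Let $\mathcal B$ consist of the exchanges $b_i:=\{0,v_i\}$ and the flips at $0$. For a translation invariant measure $m$ we set
\[
\la\xi,\xi'\ra_m:=\frac12\sum_{b\in\mathcal B}m(c_b\,\xi_b\,\xi'_b).
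\]
The Hilbert space obtained for $m=\mu_\beta$ is denoted by $\mathcal H_\beta$.

A form is \emph{closed} if, for almost every $\omega$, its sum along every finite sequence of moves leading from $\omega$ back to $\omega$ is zero. In particular $\xi_b(\omega^b)=-\xi_b(\omega)$, and $\xi_b(\omega)=0$ if $\omega^b=\omega$. Examples are
\[
(X_i)_b:=\sum_xx_i\nabla_bh_x,\quad i=1,2,\qquad
(dF)_b:=\sum_x\nabla_b(F\circ\tau_x),\quad F\text{ local}.
\]

Let $\mathcal E_\beta$ be the closure of the forms $dF$ in $\mathcal H_\beta$, and let $w_i$ be the projection of $X_i$ on $\mathcal E_\beta^\perp$. By lattice symmetry, $\la w_i,w_j\ra_{\mu_\beta}=\lambda(\beta)\delta_{ij}$, where
\begin{equation}\label{GK}
\lambda(\beta):=\inf_{F\text{ local}}\la X_1+dF,X_1+dF\ra_{\mu_\beta}.
\end{equation}
This is the variational form of the Green--Kubo formula \cite[Part~II]{S}. The thermal conductivity is $\kappa(T):=T^{-2}\lambda(1/T)$.

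The function $\lambda$ is bounded. It is upper semicontinuous, since $\mu_\beta$ depends continuously on $\beta$. Moreover,
\[
\mu_\beta\big((k_0-k_{v_1})(dF)_{b_1}\big)=-2\sum_x\Cov(k_0-k_{v_1},F\circ\tau_x)=0,
\]
while $(X_1)_{b_1}=k_0-k_{v_1}$. So the Cauchy--Schwarz inequality gives $\lambda\ge c\rho(1-\rho)$. Therefore
\[
\Phi(\beta):=\int_0^\beta\lambda(\beta')\,d\beta'
\]
is Lipschitz and strictly increasing. We write $\bar\Phi(u):=(1-u_1)\Phi(\beta_-)+u_1\Phi(\beta_+)$.

\section{Main results}\label{s5}

In terms of $\beta$, the heat equation reads
\begin{equation}\label{heat}
\partial_t\,\eps(\beta)=-\Delta\Phi(\beta),\qquad \beta|_{u_1=0}=\beta_-,\quad\beta|_{u_1=1}=\beta_+ .
\end{equation}
A \emph{weak solution} is a weakly continuous curve $e_t=\eps(\beta_t)$, with $\beta_t(u)$ in a compact subset of $(0,\infty)$, such that $\Phi(\beta_t)-\bar\Phi\in L^2_{\rm loc}([0,\infty);H^1_0(U))$ and
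\[
\int_U\phi\,(e_t-e_0)=\int_0^t\!\!\int_U\nabla\Phi(\beta_{t'})\cdot\nabla\phi\,du\,dt',\qquad\phi\in H^1_0(U).
\]

\begin{theorem}[Heat equation]\label{hydro}
Let $e_0=\eps(\beta_0)$, where $\beta_0$ is a measurable function on $U$ with values in a compact subset of $(0,\infty)$. Assume that the initial laws $\nu_0^N$ satisfy
\begin{equation}\label{prep}
e^N\to e_0\text{ in probability},\qquad N^{-2}S(\nu^N_0)\to\int_Us(e_0).
\end{equation}
Then \eqref{heat} has a unique weak solution $(e_t)$ starting from $e_0$, and $e^N(\eta(tN^2))\to e_t$ in probability for every $t\ge0$.
\end{theorem}

\begin{remark}{\rm
For continuous $\beta_0$ on $\overline U$, condition \eqref{prep} holds for the local Gibbs laws proportional to $\exp(-\sum_x\beta_0(x/N)h_x)$, because $p$ is differentiable.
}\end{remark}

\begin{theorem}[Fourier's law]\label{fourier}
For all $T_-,T_+\in(0,\infty)$,
\[
\lim_{N\to\infty}Q_N=\Phi(\beta_+)-\Phi(\beta_-)=\int_{T_+}^{T_-}\kappa(T)\,dT .
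\]
Let $\beta^*:=\Phi^{-1}(\bar\Phi)$. Then $e^N\to\eps(\beta^*)$ in $\nu^N$-probability. For every local $F$ and $\phi\in C_c(U)$,
\[
N^{-2}\sum_x\phi(x/N)\,\nu^N(F\circ\tau_x)\to\int_U\phi(u)\,\mu_{\beta^*(u)}(F)\,du .
\]
\end{theorem}

Both theorems rest on the following one.

\begin{theorem}[Closed forms]\label{closed}
Let $\beta>0$, $\beta\ne\beta_c$, and let $\xi\in\mathcal H_\beta$ be closed and even. Then $\xi-q_1X_1-q_2X_2\in\mathcal E_\beta$, where
\[
q_i:=\frac{\mu_\beta\big((k_0-k_{v_i})\xi_{b_i}\big)}{2\rho(\beta)(1-\rho(\beta))}.
\]
\end{theorem}

\begin{remark}{\rm
Near the Curie point, $\kappa$ stays between two positive constants while the specific heat diverges, so \eqref{heat} degenerates there. We prove neither the continuity of $\kappa$ nor Theorem~\ref{closed} at $\beta_c$, and neither is needed. The restriction to two dimensions comes from Theorems~\ref{static} and~\ref{mix}.
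}\end{remark}

\section{Proofs}\label{s6}

\subsection{Proof of Theorem \ref{closed}}

Subtracting $q_1X_1+q_2X_2$, we may assume $q_1=q_2=0$. We work under $\mu:=\mu^+_\beta$, write $\rho:=\rho(\beta)$, and denote $L^2$-norms by $\|\cdot\|$. Since $\xi$ is even and antisymmetric,
\begin{equation}\label{zero}
\mu(\xi_b\mid k_x,k_y)=0\quad\text{for every exchange }b=\{x,y\}.
\end{equation}

Almost every $\omega$ contains infinitely many quanta and vacancies, and exchanges can bring them next to any spin. So, if $\omega'$ differs from $\omega$ in finitely many variables and has the same energy, some finite sequence of moves leads from $\omega$ to $\omega'$. The sum of $\xi$ along it does not depend on the sequence. We denote this sum by $\gamma(\omega,\omega')$. When $\omega'$ is obtained by interchanging $k_x$ and $k_{x'}$, we denote it by $\psi_{xx'}(\omega)$.

Below $n\to\infty$, and
\[
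\ell:=\lceil\log^2n\rceil,\qquad t:=n^{1/100}.
\]
A quantity is \emph{negligible} if it is $O(n^{-a})$ for every $a$. An event is negligible if its probability is. All estimates are uniform in the sites and sets involved.

\begin{lemma}\label{long}
Let $W$ be a function of the spins in a box of radius $\ell+1$, with $0\le W\le C_0\ell^4$ and $\mu(W)\le C_0$. Let $|x-x'|_1\le20n$. There is an event $\mathcal G$, depending only on the spins and with negligible complement, such that $\mu(W\psi_{xx'}^2;\mathcal G)=o(n^2)$, uniformly in $W,x,x'$.
\end{lemma}

\noindent{\it Proof}. Take a shortest lattice path $x=z_0,\dots,z_m=x'$. Exchanges along it carry $k_x$ forward to $x'$, and then carry $k_{x'}$ back to $x$. Thus $\psi_{xx'}$ is a sum of $2m-1$ values of $\xi$. Each is evaluated at a configuration with law $\mu$ and with the original spins.

For an exchange $b$ write $\xi_b=\xi_b'+\xi_b''$, where $\xi'_b$ is the conditional expectation of $\xi_b$ given the variables within a fixed distance $r_0$ of $b$. Split $\psi_{xx'}=\psi'+\psi''$ accordingly.

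Consider one of the two passes, and condition on the value being carried. By \eqref{zero}, each term of $\psi'$ in this pass has mean zero. Distant terms depend on disjoint sets of the remaining $k$-variables, so their covariances decay exponentially by \eqref{cov}. Hence $\|\psi'\|^2\le C(r_0)n$, and $\mu(W\psi'^2)=o(n^2)$.

Let $q(\sigma):=\sum_b\mu(\xi_b''^2\mid\sigma)$, summed over the four exchanges containing $0$. Then $\mu(\psi''^2\mid\sigma)\le Cn\sum_jq\circ\tau_{z_j}$. Put
\[
\mathcal G_0:=\Big\{\sum_jW\circ\tau_{-z_j}\le(21C_0+1)n\Big\},\qquad
\mathcal G:=\bigcap_j\tau_{z_j}^{-1}\mathcal G_0 .
\]
By translation invariance,
\[
\mu(W\psi''^2;\mathcal G)\le Cn\,\mu\Big(q\sum_jW\circ\tau_{-z_j};\mathcal G_0\Big)\le Cn^2\mu(q),
\]
and $\mu(q)\to0$ as $r_0\to\infty$.

It remains to show that $\mathcal G_0^c$ is negligible. Expand the central moment of order $2a$ of the sum defining $\mathcal G_0$. By \eqref{cov}, a term in which one $z_j$ is further than $4\ell$ from all the others is negligible. There are at most $C_an^a\ell^{4a}$ other terms, each at most $(C_0\ell^4)^{2a}$. Markov's inequality finishes the proof.\quad$\square$

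\begin{lemma}\label{path}
Let $\sigma^-,\sigma^+$ be random spin configurations with laws at most $C_0\mu$ which agree outside $B(y,\ell)$. There is a random sequence $\sigma^-=\sigma^{(0)},\dots,\sigma^{(m)}=\sigma^+$, with $m\le t^6$ deterministic, whose terms have laws at most $C_0\mu$ and agree outside $B(y,t^2)$. Outside a negligible event, consecutive terms differ in at most one spin.
\end{lemma}

\noindent{\it Proof}. Run the heat-bath dynamics in $B(y,t^2)$ for time $t$ from both $\sigma^-$ and $\sigma^+$, using the same Poisson clocks and the monotone coupling. Record the first $\lfloor t^6/3\rfloor$ updates, repeating the last configuration if there are fewer. List the first trajectory forwards and then the second backwards. Each update preserves $\mu$, which gives the bound on the laws. Outside a negligible event all updates are recorded. So it suffices to show that the two configurations agree at time $t$.

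Outside a negligible event, no chain of successive rings at neighbouring sites that meets $B(y,t^2+1)$ has length $t^2/4$. Then the two configurations still agree outside $B(y,t^2/2)$. Inside this box, each coincides with the result of the dynamics on all of $\Z^2$. The latter lies below the process started from all plus, and differs from it at a given site with probability at most $C_0(m_t-m^*)$. Now use \eqref{relax}.\quad$\square$\medskip

\noindent{\it A potential.} Fix $A>1$. Constants $C_A$ and terms $o(\cdot)$ may depend on $A$, while $C$ does not. Let
\[
\Lambda:=B(0,n),\quad\Lambda':=B(0,2n),\quad R:=B(5nv_1,n),
\]
\[
Y:=\sum_{x\in B(0,3n)}\big(h_x-\mu(h_x)\big),\qquad
\theta:=\min\Big\{1,\Big(2-\frac{|Y|}{An}\Big)_+\Big\}.
\]
By \eqref{cov}, $\|Y\|\le Cn$, so $\mu(\theta\ne1)\le C/A^2$. Call $\omega$ \emph{admissible} if $\theta(\omega)>0$.

We use $R$ as a reservoir of energy. Independently of everything else, take a uniform ordering $\pi$ of $R$ and a uniform $Z\in\{-n,\dots,n\}$. For admissible $\omega$, define $\omega^*$ by resetting the quanta in $R$ so that exactly the first
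\[
m(\omega):=\lfloor\rho|R|-Y(\omega)\rfloor+Z
\]
sites of $\pi$ are occupied. Given $\omega$, this number is uniform on $2n+1$ integers within $(2A+2)n$ of $\rho|R|$. The local limit theorem for the binomial law therefore gives:
\begin{description}
\item[(R)] Given an admissible $\omega$, the law of the quanta of $\omega^*$ in $R$ is at most $C_A$ times the Bernoulli law. This remains true if $m(\omega)$ is shifted by at most $n$.
\end{description}

Let $\mathcal A$ be generated by $\pi$, $Z$ and the variables outside $\Lambda'$. If admissible $\omega,\omega'$ agree outside $\Lambda'$, then $\omega^*$ and $\omega'^*$ have the same energy. Hence there is a measurable function $V=V(\omega,\pi,Z)$ with
\[
V(\omega')-V(\omega)=\gamma(\omega^*,\omega'^*)
\]
for all such pairs. It is determined up to an $\mathcal A$-measurable summand. For $K>0$ put
\[
\varphi:=\theta\exp(\mathrm iV/K),
\]
and choose the summand so that $\E(\varphi\mid\mathcal A)$ is real and non-negative.

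\begin{lemma}\label{key}
Let $\zeta$ be $\sigma_y$ or $k_y$. Suppose that either

{\rm(a)} $y\in\Lambda'$, and $\mathcal D$ is generated by $\mathcal A$ and some variables other than $\zeta$, or

{\rm(b)} $y\in\Lambda$, and $\mathcal D$ is generated by all variables in $\Lambda$ other than $\zeta$.

\noindent Then, for a sequence $\delta_n\to0$ and uniformly in $K$, $\zeta$, $\mathcal D$,
\[
\|\Cov(\varphi,\zeta\mid\mathcal D)\|\le\frac C{An}+\frac{\delta_nn}K+o\Big(\frac1n\Big).
\]
\end{lemma}

\noindent{\it Proof}. We treat $\zeta=\sigma_y$ first.

{\it Reduction to a coupling.} Let $S$ be the set of sites of $B(y,\ell)$ whose spins are not among the generators of $\mathcal D$. In both cases $y\in S\subset\Lambda'$. Let $\mathcal D'\supset\mathcal D$ be generated by $\pi$, $Z$ and all variables except the spins in $S$. Put $f:=\E(\sigma_y\mid\mathcal D')$. Then
\[
\Cov(\varphi,\sigma_y\mid\mathcal D)=\E\big(\Cov(\varphi,\sigma_y\mid\mathcal D')\mid\mathcal D\big)+\Cov(\varphi,f\mid\mathcal D).
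\]
Given $\mathcal D$, the function $f$ depends only on the spins $\sigma_z$ on the outer boundary of $B(y,\ell)$, and $\sum_z\sigma_z-f$ is increasing. By the FKG inequality,
\[
\E\operatorname{Var}(f\mid\mathcal D)=\E\Cov(\sigma_y,f\mid\mathcal D)\le\sum_z\E\Cov(\sigma_y,\sigma_z\mid\mathcal D).
\]
This is negligible by \eqref{condcov}. Since $|\varphi|\le1$, so is $\|\Cov(\varphi,f\mid\mathcal D)\|$.

Given $\mathcal D'$, couple the spins conditioned on $\sigma_y=-1$ and on $\sigma_y=1$ monotonically, by a rule depending only on the spins adjacent to $S$. This gives $\omega^\pm=(\sigma^\pm,k)$, with laws at most $C\mu$, and
\[
\|\Cov(\varphi,\sigma_y\mid\mathcal D')\|\le\|\varphi(\omega^+)-\varphi(\omega^-)\|.
\]
The conditional probability that $\sigma^+_z\ne\sigma^-_z$ is at most $C\Cov(\sigma_y,\sigma_z\mid\mathcal D')$. By \eqref{condcov} and the triangle inequality, the integer $j:=H(\omega^+)-H(\omega^-)$ satisfies $\|j\|\le C$. Also $|j|\le C\ell^2$. Now
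\begin{equation}\label{dphi}
|\varphi(\omega^+)-\varphi(\omega^-)|\le\frac{|j|}{An}+\mathbf 1\{\omega^\pm\text{ admissible}\}\min\Big\{2,\frac{|\gamma(\omega^{-*},\omega^{+*})|}K\Big\}.
\end{equation}
It thus suffices to show that $\gamma(\omega^{-*},\omega^{+*})$ has norm $o(n)$ on the event that $\omega^\pm$ are admissible, after discarding negligible events.

{\it A path from $\omega^{-*}$ to $\omega^{+*}$.} Take the sequence $(\sigma^{(i)})$ of Lemma~\ref{path}, independently of $k,\pi,Z$. We use $B:=B(y,r)$, $r:=\lceil t^{10}\rceil$, as a second, nearby reservoir. Represent the quanta in $B$ as the first $m'$ sites of a uniform ordering of $B$, with $m'$ binomial and independent of the ordering. Discard the event $|m'-\rho|B||>r^{3/2}$.

Let $[\sigma,a,a']$ be the configuration with spins $\sigma$, with the first $m(\omega^-)+a$ sites of $R$ and the first $m'+a'$ sites of $B$ occupied, and with the other quanta unchanged. For $|a'|\le r^{1/2}$, the binomial probabilities of $m'$ and $m'+a'$ differ by a factor at most $(1+Cr^{-1/2})^{|a'|}\le C$. Together with (R) this gives:
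\begin{description}
\item[(R$'$)] Condition on $(\sigma^{(i)})$, and let $|a|,|a'|\le r^{1/2}$. On the retained event, the law of all the quanta of $[\sigma,a,a']$ is at most $C_A$ times the Bernoulli law.
\end{description}
We go from $\omega^{-*}=[\sigma^-,0,0]$ to $\omega^{+*}=[\sigma^+,-j,0]$ in two stages.

In the first stage we pass to $[\sigma^-,-j,j]$ by moving $|j|$ quanta, one at a time, between $R$ and $B$. Given the current configuration, the pair $(x,x')$ used in a step is uniform on a subset of $R\times B$ of relative size at least $c$. By (R$'$), the second moment of the contribution of this stage is at most
\[
\frac{C_A}{|R||B|}\sum_{x\in R,\,x'\in B}\mu(W\psi_{xx'}^2;\mathcal G_{xx'}).
\]
Here $W(\sigma)$ is $\E(j^2\mid\sigma^-=\sigma)$ times the density of the law of $\sigma^-$. This function satisfies the hypotheses of Lemma~\ref{long}. The events $\mathcal G_{xx'}$ come from that lemma, and we have discarded the event that $\sigma^-$ fails to lie in all of them. The bound is $o(n^2)$.

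In the second stage we pass through the configurations
\[
[\sigma^{(i)},\,-j,\,j-H(\sigma^{(i)})+H(\sigma^-)],
\]
where the energy difference is taken at fixed quanta. They all have the same energy, and the shifts are $O(t^4)=o(r^{1/2})$. By (R$'$) and Lemma~\ref{path}, their laws on the retained event are at most $C_A\mu$.

A step of this stage reverses at most one spin in $B$ and adds or removes at most two quanta in $B$. To realize it, bring the relevant $k$-variables next to the spin by exchanges, perform a flip, and undo the exchanges. If the spin energy does not change, use one quantum and one vacancy of $B$, and interchange them afterwards. Thus each step is realized by one of at most $Cr^6$ fixed sequences of at most $Cr$ moves. Along a fixed sequence, the sum of $\xi$ has norm at most $Cr$ under $\mu$. So the second stage contributes at most $C_At^6r^7=o(n)$ in norm. This proves the lemma for $\zeta=\sigma_y$.

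For $\zeta=k_y$, let $\omega^-$ and $\omega^+$ be $\omega$ with $k_y$ set to $0$ and $1$. The norm of the covariance is again at most $\|\varphi(\omega^+)-\varphi(\omega^-)\|$, and \eqref{dphi} holds with $j=1$. Now $\omega^{+*}$ arises from $\omega^{-*}$ by moving a uniformly chosen quantum of $R$ to $y$. We conclude by (R) and Lemma~\ref{long} with $W=1$.\quad$\square$\medskip

\noindent{\it End of the proof.} We may assume $\delta_n\ge1/n$. Take $K:=\delta_n^{1/2}n^2$. Then $K\to\infty$, $K=o(n^2)$, and the bound of Lemma~\ref{key} is $(C/A+o(1))/n$.

Starting from $\mathcal A$, reveal the $O(n^2)$ variables of $\Lambda'$ one by one. Each takes two values, with conditional probabilities bounded below. So each martingale increment of $\varphi$ is at most $C|\Cov(\varphi,\zeta\mid\mathcal D)|$, with $\mathcal D$ as in (a). Hence $\|\varphi-\E(\varphi\mid\mathcal A)\|\le C/A+o(1)$. Since $\E(\varphi\mid\mathcal A)\ge0$ and $\|1-|\varphi|\|\le C/A$, we get
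\begin{equation}\label{one}
\|\varphi-1\|\le C/A+o(1).
\end{equation}

Define the local function $f_n:=K\,\E(\operatorname{Im}\varphi\mid\omega_\Lambda)$. Suppose that $b$ is supported in $\Lambda$. Then the move commutes with this conditional expectation and leaves $Y$ unchanged, and
\[
K\nabla_b\varphi=K\varphi\,\big(\exp(\mathrm i\xi_b(\omega^*)/K)-1\big).
\]
By (R) and dominated convergence, the right side differs from $\mathrm i\varphi\,\xi_b(\omega^*)$ by $o(1)$ in norm. Approximating $\xi_b$ by a local function and using (R) again, we may replace $\omega^*$ by $\omega$ at a cost $o(1)$. By \eqref{one},
\[
\|\nabla_bf_n-\mu(\xi_b\mid\omega_\Lambda)\|\le\|(\varphi-1)\xi_b\|+o(1)\le\delta(A)+o(1),
\]
where $\delta(A):=CA^{-1/2}+2\max_{b\in\mathcal B}\|\xi_b\mathbf 1\{|\xi_b|>A^{1/2}\}\|$. By martingale convergence, $\|\mu(\xi_b\mid\omega_\Lambda)-\xi_b\|\to0$ as the distance from $b$ to $\Lambda^c$ grows.

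There are $O(n)$ other moves with $\nabla_bf_n\ne0$. Each reverses at most three variables, and reversing a variable changes $\mu$ by a bounded density. So case (b) of Lemma~\ref{key} gives $\|\nabla_bf_n\|\le CK/n=o(n)$ for them. For $F_n:=f_n/|\Lambda|$ we have
\[
(dF_n)_b=|\Lambda|^{-1}\sum_x(\nabla_{b-x}f_n)\circ\tau_x,
\]
and therefore $\limsup_n\|(dF_n)_b-\xi_b\|\le\delta(A)$. Letting $A\to\infty$, we see that $\xi$ is a limit in $L^2(\mu)$ of forms $dF$.

If $\beta<\beta_c$, then $\mu=\mu_\beta$ and we are done. If $\beta>\beta_c$, we must make $F$ even. Let $M_r$ be the average spin in $B(0,r)$. Let $g$ be Lipschitz, with $g=0$ on $[-1,0]$ and $g=1$ on $[m^*/2,1]$. The function
\[
F^{(r)}(\sigma,k):=g(M_r)F(\sigma,k)+g(-M_r)F(-\sigma,k)
\]
is even. The sum defining $(d(F^{(r)}-F))_b$ has $O(1)$ bounded terms and $O(r^2)$ terms of size $O(r^{-2})$. For large $r$, each vanishes unless the corresponding translate of $M_r$ is below $3m^*/4$. By the ergodic theorem, $dF^{(r)}\to dF$ in $L^2(\mu)$. Even forms have the same norm under $\mu$ and $\mu_\beta$, so $\xi\in\mathcal E_\beta$.\quad$\square$

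\subsection{Proof of Theorems \ref{hydro} and \ref{fourier}}

We treat the two theorems together. Let $\nu_t$ be the law at time $tN^2$, $0\le t\le t_0$, starting either from $\nu_0^N$ or from $\nu^N$. We may assume that $\nu_t$ is even. Indeed, symmetrization does not affect the profiles and changes the entropy by at most $\log2$. We pass to subsequences freely, since the limits will turn out to be unique.

Fix $0<\beta_1<\beta_2$ such that $[\beta_1,\beta_2]$ contains $\beta_\pm$ and, in the first case, the range of $\beta_0$. Put $I:=(\beta_1,\beta_2)\setminus\{\beta_c\}$.\medskip

\noindent{\it Step 1. Entropy production.} Let
\[
D_t:=\frac12\sum_{b,\eta}c_b(\eta)\big(\nu_t(\eta)-\nu_t(\eta^b)\big)\log\frac{\nu_t(\eta)}{\nu_t(\eta^b)}.
\]
Let $D_t^\partial:=\frac12\sum(a-a')\log(a/a')$, summed over the bath transitions $\eta\to\eta'$. Here $a$ is $\nu_t(\eta)$ times the rate, and $a'$ is the same quantity for the reverse transition. For any function $G$,
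\begin{equation}\label{LG}
\nu_t(LG)=\frac12\sum_{b,\eta}c_b(\eta)\big(\nu_t(\eta)-\nu_t(\eta^b)\big)\nabla_bG(\eta).
\end{equation}
The inequality $(a-a')\log(a/a')\ge2(a-a')^2/(a+a')$ gives
\begin{equation}\label{TV}
\sum_{b,\eta}|\nu_t(\eta)-\nu_t(\eta^b)|\le CN\sqrt{D_t},\qquad\sum_{\rm bath}|a-a'|\le C\sqrt{ND^\partial_t}.
\end{equation}

Let $\bar\beta_N(x)$ equal $\beta_-$ for $x_1\le2$, equal $\beta_+$ for $x_1\ge N-1$, and be affine in between. Put $H_N:=\sum_x\bar\beta_N(x)h_x$. A bath transition changes $H_N$ by $\beta_\pm\Delta H$. So detailed balance of the baths yields
\begin{equation}\label{balance}
\int_0^{t_0}(D_t+D_t^\partial)\,dt=N^{-2}\big[S(\nu_t)-\nu_t(H_N)\big]_0^{t_0}+\int_0^{t_0}\nu_t(LH_N)\,dt .
\end{equation}
The first term on the right is bounded. Since $|\nabla_bH_N|\le C/N$, we have $|\nu_t(LH_N)|\le C\sqrt{D_t}$. Hence $\int_0^{t_0}(D_t+D_t^\partial)\,dt\le C$.\medskip

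\noindent{\it Step 2. Passage to the limit.} Let $z=(t,e,\rho,u)$, where $e,\rho$ are profiles with $0\le e\le2$ and $0\le\rho\le1$, and $u\in\overline U$. The pairs $(z,\omega)$ form a compact metrizable space. With $z_N:=(t,e^N(\eta),\rho^N(\eta),x/N)$, define measures on it by
\begin{align*}
M^N(\phi)&:=N^{-2}\int_0^{t_0}\sum_{x,\eta}\nu_t(\eta)\,\phi(z_N,\tau_x\eta)\,dt,\\
Y^N_b(\phi)&:=N^{-1}\int_0^{t_0}\sum_{x,\eta}\big(\nu_t(\eta)-\nu_t(\eta^{b+x})\big)\phi(z_N,\tau_x\eta)\,dt,\qquad b\in\mathcal B.
\end{align*}
Here $2\le x_1\le N-1$, and $\eta$ is extended periodically in $x_2$ and arbitrarily beyond the ends. By \eqref{TV} the total variations are bounded. By the same argument, any $o(N^2)$ sites $x$ contribute $o(1)$.

Let $M$ and $Y_b$ be weak limits, and disintegrate
\[
M=\mathbf P(dt,de,d\rho)\,du\,m_z(d\omega).
\]
We write $\bE$ for the integral with respect to $\mathbf P\,du$. The inequality
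\[
2N^{-1}(a-a')\phi\le(a-a')\log(a/a')+N^{-2}\phi^2(a+a')/2
\]
and duality show that $Y_b=\xi_b(z,\omega)M$, and that $\Xi(z):=\la\xi,\xi\ra_{m_z}^{1/2}$ satisfies
\begin{equation}\label{lsc}
\bE\,\Xi^2\le\liminf_N\int_0^{t_0}D_t\,dt.
\end{equation}

A move, or a fixed shift of $x$, changes $z_N$ by $o(1)$. Together with \eqref{TV} this shows that, for almost every $z$, the measure $m_z$ is even and invariant under translations and moves. By construction, $m_z(h_0)=e(u)$ and $m_z(k_0)=\rho(u)$. The differences $\nu_t(\eta)-\nu_t(\eta^b)$ sum to zero along every closed sequence of moves, and being closed is a local condition on the starting point. Hence $\xi(z,\cdot)$ defines an even closed form for $m_z$. Define the current by
\[
J_i(z):=\la\xi,X_i\ra_{m_z}.
\]

We use the following consequence of \eqref{LG}. Suppose that $N\nabla_{b+x}G_N=\phi_b(z_N,\tau_x\eta)+o(1)$ uniformly, with $\phi_b$ continuous, except at $O(N)$ sites where the left side is bounded. Then
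\begin{equation}\label{limit}
\int_0^{t_0}\nu_t(LG_N)\,dt\to\bE\la\xi,\phi\ra_{m_z},
\end{equation}
and likewise on subintervals of time. We apply this in three ways.

(i) Let $\Psi(e)$ be a $C^2$ function of finitely many integrals $\int\phi e$, $\phi\in C_c^\infty(U)$. Alternatively, let $\Psi(e)=\int\zeta\,G(e*\jmath_\delta)$, with $\zeta\in C_c^\infty(U)$, $G\in C^2$ and a radial mollifier $\jmath_\delta$ of small radius $\delta$. The functional derivative $\Psi'(e)$ lies in $C_c^\infty(U)$, and the baths do not change $\Psi(e^N)$.

By \eqref{LG} and \eqref{TV}, the functions $t\mapsto\nu_t(\Psi(e^N))$ are equicontinuous. So we may assume that the law of $e^N$ under $\nu_t$ has a limit $P_t$ for every $t$. The $(t,e)$-marginal of $\mathbf P$ is then $dt\,P_t(de)$. Taking $G_N=N^2\Psi(e^N)$ we obtain
\begin{equation}\label{cont}
P_t(\Psi)-P_0(\Psi)=\bE\big(\mathbf 1_{[0,t]}\,J\cdot\nabla\Psi'(e)\big).
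\end{equation}

(ii) Take $G_N=N^{-1}\Psi(e^N)\sum_xg(t,x/N)F\circ\tau_x$, with $F$ local and $g\in C_c^\infty((0,t_0)\times U)$. Then
\[
\int\nu_t(LG_N)\,dt=-N^{-2}\int\nu_t(\partial_tG_N)\,dt\to0.
\]
Since $\nabla_b\Psi(e^N)=O(N^{-3})$, formula \eqref{limit} applies with $\phi=\Psi g\,dF$. Hence
\begin{equation}\label{coclosed}
\bE\big(f(t,e,u)\la\xi,dF\ra_{m_z}\big)=0\quad\text{for all bounded measurable }f.
\end{equation}

(iii) Take $G_N=H_N$ in \eqref{balance}, and let $\bar\beta(u):=(1-u_1)\beta_-+u_1\beta_+$. We claim that
\begin{equation}\label{ineq}
\bE\,\Xi^2\le\Big[P_t\Big(\int(s(e)-\bar\beta e)\Big)\Big]_0^{t_0}+\bE(J\cdot\nabla\bar\beta).
\end{equation}
In the stationary case this follows from \eqref{lsc}, since the brackets in \eqref{balance} and \eqref{ineq} both vanish. In the other case we use \eqref{prep} at time $0$, and we need $\limsup N^{-2}S(\nu_{t_0})\le P_{t_0}(\int s(e))$.

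To see this, take $f_1,\dots,f_m\in C(\overline U)$. The partition function $Z_i$ of $\sum_xf_i(x/N)h_x$ satisfies $N^{-2}\log Z_i\to\int p(f_i)$. The relative entropy of $\nu_{t_0}$ with respect to the average of the $m$ corresponding Gibbs laws is non-negative. So the $\limsup$ is at most $P_{t_0}\big(\min_i\int(f_ie+p(f_i))\big)$. Now let the $f_i$ run through a dense sequence.\medskip

\noindent{\it Step 3. Local equilibrium.} Let $\Psi(t,e,\rho)$ be a smooth cylinder function and let $g\in C^\infty(\overline U)$. A transition changes $\Psi$ by $O(N^{-2})$, so
\[
\tfrac12Y^N_{b_i}\big(\Psi g\,(k_0-k_{v_i})\big)=N^{-1}\int_0^{t_0}\sum_xg(x/N)\,\nu_t\big(\Psi\,(k_x-k_{x+v_i})\big)dt+o(1).
\]
Sum by parts. A bath creates a quantum at rate $\rho(\beta_\pm)$ and removes it at rate $1-\rho(\beta_\pm)$. Thus the second bound in \eqref{TV} lets us replace $k_x$ by $\rho(\beta_\pm)$ in the boundary terms. It follows that, $\mathbf P$-almost everywhere, $\rho\in H^1(U)$ with traces $\rho(\beta_-)$ and $\rho(\beta_+)$, and
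\begin{equation}\label{grad}
\partial_i\rho(u)=-\tfrac12\,m_z\big((k_0-k_{v_i})\xi_{b_i}\big).
\end{equation}

Whenever a given move acts, it reverses a certain variable $k_y$. By invariance, it therefore acts with $m_z$-probability at most $2\min\{\rho(u),1-\rho(u)\}$. Hence
\begin{equation}\label{deg}
|\nabla\rho|+|J|\le C\sqrt{\rho(1-\rho)}\;\Xi,\qquad\Xi=0\ \text{ where }\rho\in\{0,1\}.
\end{equation}

Next comes a two-block argument \cite{GPV}. Fix $y\ne0$ and let $0<|y'|\le\delta N$. Interchanging $k_{x+y}$ and $k_{x+y'}$ takes $O(\delta N)$ exchanges. By \eqref{TV}, the averages of $\nu_t(k_xk_{x+y})$ and $\nu_t(k_xk_{x+y'})$ over $x$ and $t$ differ by $O(\delta)$. Averaging over $y'$, and letting $N\to\infty$ and then $\delta\to0$, gives
\[
\bE\,m_z(k_0k_y)=\bE\,\rho(u)^2 .
\]
Under $m_z$ the quanta are exchangeable given the spins. Their density has mean $\rho(u)$, and by the last identity its variance is zero. By de Finetti's theorem they are Bernoulli with density $\rho(u)$ and independent of the spins.

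Where $0<\rho(u)<1$, define $\beta(u):=\log((1-\rho(u))/\rho(u))$. Invariance under flips now says that reversing a spin multiplies $m_z$ by $\exp(-\beta(u)\Delta H)$. So $m_z$ is an even Gibbs measure, and Theorem~\ref{static} gives
\begin{equation}\label{leq}
m_z=\mu_{\beta(u)},\qquad e(u)=\eps(\beta(u))\qquad\text{where }0<\rho(u)<1 .
\end{equation}
We call the points with $\rho(u)\in\{0,1\}$ \emph{frozen}. There the energy is not yet determined. For example, wide straight stripes of spins without quanta admit no move.\medskip

\noindent{\it Step 4. The current.} Let $\Gamma$ be the set of non-frozen $z$ with $\beta(u)\in I$. By \eqref{grad}, the numbers $q_i$ of Theorem~\ref{closed} equal $\partial_i\beta:=-\partial_i\rho/(\rho(1-\rho))$. Hence, on $\Gamma$,
\begin{equation}\label{good}
\la\xi,w_i\ra_{m_z}=\lambda(\beta)\partial_i\beta,\qquad\Xi^2\ge\lambda(\beta)|\nabla\beta|^2 .
\end{equation}
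Let $\tilde J:=\lambda(\beta)\nabla\beta$ on $\Gamma$, and $\tilde J:=J$ elsewhere. The bound \eqref{deg} also holds for $\tilde J$. We claim that
\begin{equation}\label{replace}
\bE\big(f(t,e,u)(J-\tilde J)\big)=0\quad\text{for all bounded measurable }f.
\end{equation}

Indeed, $J_i-\tilde J_i=\la\xi,X_i-w_i\ra_{m_z}$ on $\Gamma$. Given $\delta>0$, partition $I$ into countably many Borel sets $I_m$ such that, for some local $F_m$ and all $\beta\in I_m$,
\[
\|X_i-w_i-dF_m\|_{\mathcal H_\beta}^2=\|X_i-dF_m\|_{\mathcal H_\beta}^2-\lambda(\beta)\le\delta^2 .
\]
If $e(u)\in\eps(I_m)$, then either $\beta(u)\in I_m$ or $\Xi=0$. So $J_i-\tilde J_i$ differs from $\sum_m\mathbf 1\{e(u)\in\eps(I_m)\}\la\xi,dF_m\ra_{m_z}$ by at most $\delta\,\Xi$. Now \eqref{coclosed} gives \eqref{replace}. In particular, \eqref{cont} holds with $\tilde J$ in place of $J$.\medskip

\noindent{\it Step 5. A chain rule.} Let $\hat\eps:[0,1]\to[0,2]$ be the continuous function with $\hat\eps(\rho(\beta))=\eps(\beta)$. Let $G\in C^2[0,2]$, with $G''$ supported in a compact subset of $\eps(I)$, and put $g:=G'\circ\hat\eps\in C^1[0,1]$. We show that, for $\zeta\in C_c^\infty(U)$,
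\begin{equation}\label{chain}
\Big[P_t\Big(\int\zeta\,G(e)\Big)\Big]_0^{t_0}=\bE\big(\tilde J\cdot\nabla(\zeta g(\rho))\big).
\end{equation}

Denote convolution with $\jmath_\delta$ by a subscript $\delta$. By \eqref{cont},
\[
\Big[P_t\Big(\int\zeta\,G(e_\delta)\Big)\Big]_0^{t_0}=\bE\big(G'(e_\delta)\tilde J_\delta\cdot\nabla\zeta\big)+\bE(\zeta R_\delta),\qquad R_\delta:=G''(e_\delta)\nabla e_\delta\cdot\tilde J_\delta .
\]
Since $\tilde J=0$ at frozen points, the first term on the right tends to $\bE(g(\rho)\tilde J\cdot\nabla\zeta)$.

For the second term, let $\operatorname{av}$ denote the average over the disc of radius $\delta$ about $u$. Put $a:=\rho_\delta(u)$ and $\alpha:=(\operatorname{av}\Xi^2)^{1/2}$. By \eqref{deg} and Poincar\'e's inequality,
\[
|\nabla\rho_\delta|+|\tilde J_\delta|\le C\alpha,\qquad\operatorname{av}|\rho-a|^2\le C\delta^2\alpha^2 .
\]
Also $|\nabla e_\delta|\le C/\delta$. We claim that $|R_\delta|\le C\alpha^2$. Let $\mathcal K\subset\eps(I)$ be a compact neighbourhood of the support of $G''$.

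Suppose first that $\hat\eps(a)\in\mathcal K$. Then
\[
|e-\hat\eps(a)-\hat\eps'(a)(\rho-a)|\le C|\rho-a|^2\quad\text{a.e.}
\]
This is Taylor's formula when $\rho$ is near $a$, and it follows from boundedness otherwise. Therefore
\begin{equation}\label{taylor}
|\nabla e_\delta-\hat\eps'(a)\nabla\rho_\delta|\le C\min\{\delta\alpha^2,1/\delta\}\le C\alpha,
\end{equation}
and the claim holds.

Suppose next that $\hat\eps(a)\notin\mathcal K$ and $G''(e_\delta)\ne0$. Then $|e_\delta-\hat\eps(a)|\ge c$. By \eqref{leq} and the uniform continuity of $\hat\eps$, either $\delta\alpha\ge c'$, or the frozen points fill a fraction at least $c'$ of the disc. In the first case $|\nabla e_\delta|\le C\alpha$. In the second case we apply Poincar\'e's inequality to $\sqrt{\rho(1-\rho)}$. This function vanishes at frozen points and has gradient at most $C\Xi$. We get $\operatorname{av}(\rho(1-\rho))\le C\delta^2\alpha^2$, and then $|\tilde J_\delta|\le C\delta\alpha^2$ by \eqref{deg}. The claim holds in both cases.

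Now let $u$ be a Lebesgue point of $e$, $\rho$, $\nabla\rho$, $\tilde J$ and $\Xi^2$, and let $\delta\to0$. If $u$ is frozen, then $\alpha\to0$, so $R_\delta\to0$. If $e(u)$ lies outside the support of $G''$, then $R_\delta=0$ for small $\delta$. In the remaining case \eqref{taylor} applies for small $\delta$. In all cases $R_\delta\to\tilde J\cdot\nabla g(\rho)$. The majorants $C\alpha^2$ converge in $L^1$, so \eqref{chain} follows by dominated convergence.

Let $\bar g$ be the affine function of $u_1$ with the same traces as $g(\rho)$. Subtract from \eqref{chain} the identity \eqref{cont} for $\Psi(e)=\int\zeta\bar ge$. Since $g(\rho)-\bar g\in H^1_0(U)$, Hardy's inequality lets us send $\zeta$ to $1$ along standard cut-offs. We obtain
\begin{equation}\label{chain2}
\Big[P_t\Big(\int(G(e)-\bar ge)\Big)\Big]_0^{t_0}+\bE(J\cdot\nabla\bar g)=\bE\big(\tilde J\cdot\nabla g(\rho)\big).
\end{equation}
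\smallskip

\noindent{\it Step 6. Critical and frozen points.} Let $\hat s$ equal $s$ on $\eps([\beta_1,\beta_2])$, continued by its tangent lines outside this interval. Then $\hat s\ge s$. In \eqref{chain2} take $G''=\chi s''$, where $\chi\in C_c(\eps(I))$, $0\le\chi\le1$, increases to $1$ on $\eps(I)$. With suitable constants of integration, $G\to\hat s$ in $C^1$, and so $\bar g\to\bar\beta$. Also $\tilde J\cdot\nabla g(\rho)=\mathbf 1_\Gamma\,\chi(e)\lambda(\beta)|\nabla\beta|^2$. Hence
\[
\Big[P_t\Big(\int(\hat s(e)-\bar\beta e)\Big)\Big]_0^{t_0}+\bE(J\cdot\nabla\bar\beta)=\bE\big(\mathbf 1_\Gamma\,\lambda(\beta)|\nabla\beta|^2\big).
\]
The left side is at least the right side of \eqref{ineq}. Indeed, both brackets vanish in the stationary case, and in the other case $\hat s\ge s$ with equality at $e_0$. By \eqref{good}, we conclude that $\bE\,\Xi^2\le\bE(\mathbf 1_\Gamma\Xi^2)$. Thus $\Xi=0$ outside $\Gamma$.

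By \eqref{deg}, $\nabla\rho$ and $\tilde J$ vanish outside $\Gamma$. The distance from $\rho(u)$ to $\rho([\beta_1,\beta_2])$ then has zero gradient and zero traces, so it is zero. Consequently, almost everywhere,
\begin{equation}\label{final}
\beta\in[\beta_1,\beta_2],\qquad e=\eps(\beta),\qquad\tilde J=\nabla\Phi(\beta).
\end{equation}
\smallskip

\noindent{\it Step 7. Conclusion.} Put $\Theta(e):=\Phi(s'(e))-\bar\Phi$. It lies in $H_0^1(U)$ for $dt\,P_t$-almost every $e$, and its $H^1$-norm is square integrable. By \eqref{cont}, \eqref{replace} and \eqref{final},
\begin{equation}\label{stat}
\frac d{dt}P_t\Big(f\Big(\int\phi e\Big)\Big)=P_t\Big(f'\Big(\int\phi e\Big)\int\nabla\Theta(e)\cdot\nabla\phi\Big)
\end{equation}
in integrated form, for $f\in C^2(\R)$ and $\phi\in C_c^\infty(U)$. By density this extends to $\phi\in H^1_0(U)$.

Let $(P'_t)$ be another family with these properties. Apply \eqref{stat} to both families, with $f(a)=a$ and $f(a)=a^2$, and with $\phi$ running through an orthonormal basis of Dirichlet eigenfunctions of $-\Delta$. Dividing by the eigenvalues and summing, we get
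\begin{equation}\label{contract}
\frac d{dt}\iint\|e-e'\|_{H^{-1}}^2\,dP_t\,dP_t'=2\iint\Big(\int_U(e-e')\big(\Theta(e)-\Theta(e')\big)\Big)dP_t\,dP'_t .
\end{equation}
Since $\Phi\circ s'$ is strictly decreasing, the inner integral is negative unless $e=e'$.

In the setting of Theorem~\ref{hydro}, $P_0$ is the point mass at $e_0$. Taking $P'=P$ shows that each $P_t$ is a point mass, at $e_t$ say. By \eqref{final} and \eqref{stat}, $(e_t)$ is a weak solution. The point masses along any other weak solution also satisfy \eqref{stat}, so \eqref{contract} gives uniqueness. This proves Theorem~\ref{hydro}.

In the stationary case $P_t$ does not depend on $t$. Let $P'_t$ be the point mass at $\eps(\beta^*)$, where $\Theta=0$. The left side of \eqref{contract} vanishes, so $P_t=P'_t$. Local equilibrium now follows from \eqref{leq} and the definition of $M$.

Finally, define $G_N$ as $H_N$, with $0$ and $1$ in place of $\beta_-$ and $\beta_+$. By stationarity the right bath removes energy at the mean rate $Q_N$, and $Q_N=\nu^N(LG_N)$. By \eqref{limit}, \eqref{replace} and \eqref{final},
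\[
Q_N\to t_0^{-1}\,\bE J_1=\int_U\partial_1\bar\Phi=\Phi(\beta_+)-\Phi(\beta_-).
\]
This proves Theorem~\ref{fourier}.\quad$\square$

\end{document}
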